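\documentclass{amsart}
\usepackage{enumerate,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SC}{\mathcal{SC}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\col}{\mathrm{c}}
\newcommand{\wo}{w_\circ}
\newcommand{\dwo}{\dot w_\circ}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\defn}[1]{\emph{#1}}

\title{Cluster algebras for multi-cluster complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for any crystallographic root system~$\Phi$ and any~$k\ge1$, the faces of the $k$th multi-cluster complex of~$\Phi$ support a monomial basis of the cluster algebra of type~$\Phi\,\square\,C_k$.
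\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cluster complexes were introduced by S.~Fomin and A.~Zelevinsky~\cite{FZY,FZ2} to describe cluster algebras of finite type. Their vertices are the cluster variables, and the monomials supported on their faces form a basis of the algebra, see~\cite{CK,GHKK,INT}. C.~Ceballos, J.-P.~Labb\'e, and C.~Stump realized them in~\cite{CLS} as the case~$k=1$ of a family of spherical subword complexes, the multi-cluster complexes~$\SC_k(\Phi)$. These are the complexes of $k$-triangulations in type~$A$, and their links give all spherical subword complexes of finite type. The subword description has since clarified the geometry of the case~$k=1$. For instance, V.~Pilaud and C.~Stump located the vertex barycenter of generalized associahedra in~\cite{PS} by rotating the underlying word. However, to our knowledge, no cluster algebra was known to play for~$\SC_k(\Phi)$ the role that the finite type cluster algebra plays for~$\SC_1(\Phi)$. We lift the rotation of words to the Lie group to prove that such an algebra always exists.

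\begin{theorem}
\label{thm:main}
Let~$\Phi$ be an irreducible crystallographic root system, let~$k\ge1$, and let~$\cA_k(\Phi)$ be the coefficient-free complex cluster algebra of type~$\Phi\,\square\,C_k$. There are cluster variables of~$\cA_k(\Phi)$, indexed by the vertices of~$\SC_k(\Phi)$, such that the monomials supported on the faces of~$\SC_k(\Phi)$ form a linear basis of~$\cA_k(\Phi)$. The rotation and the reflection of~$\SC_k(\Phi)$ are induced by automorphisms of~$\cA_k(\Phi)$.
\end{theorem}

The algebra~$\cA_k(\Phi)$ has in general infinitely many cluster variables. The theorem selects finitely many of them as generators. We also show that~$\cA_k(\Phi)$ degenerates to the Stanley--Reisner ring of~$\SC_k(\Phi)$, so that it has a presentation with one relation for each minimal non-face. The proof makes no use of the classification of root systems. It needs a Lie group, and therefore does not cover the non-crystallographic types.

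For~$k=1$, we recover the basis of cluster monomials, and the degeneration is due to N.~Ilten, A.~N\'ajera Ch\'avez, and H.~Treffinger~\cite{INT}. For~$k\ge2$, the closest results concern types~$A$ and~$B$ and do not involve cluster algebras. J.~Jonsson and V.~Welker~\cite{JW} degenerated Pfaffian ideals to complexes of $k$-triangulations, and L.~Crespo Ruiz and F.~Santos~\cite{CS} found the weights that do so. A type~$B$ analogue was conjectured by D.~Soll and V.~Welker~\cite{SoW}, see~\cite{CLS} for its resolution. S.~Morier-Genoud~\cite{MG} related the cluster algebras built from~$A_n$ and~$C_2$ to symplectic friezes. Finally, A.~Knutson~\cite{Kn} degenerated Kazhdan--Lusztig varieties to subword complexes in all types. The variety that we use is instead defined by a condition invariant under the rotation of the word, and this invariance produces the exchange relations of type~$C_k$.

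One might expect that the faces of~$\SC_k(\Phi)$ are sets of compatible cluster variables, so that our monomials would be cluster monomials. This holds for~$k=1$, but it fails for~$\Phi=A_1$ and~$k=2$, see Example~\ref{exm:rankOne}.

\section{Multi-cluster complexes and cluster algebras}

\subsection{Root systems}

Fix an irreducible crystallographic root system~$\Phi$ of rank~$n$, with Weyl group~$(W,S)$, Coxeter number~$h$, and~$N$ positive roots. We denote by~$\alpha_s$, $\alpha_s^\vee$, and~$\omega_s$ the simple roots, simple coroots, and fundamental weights. We set~$a_{s's}:=\langle\alpha_s,\alpha_{s'}^\vee\rangle$, so that~$\alpha_s=\sum_{s'}a_{s's}\omega_{s'}$, and we write~$s'\sim s$ if~$a_{s's}<0$. Let~$\wo$ be the longest element of~$W$, and let~$\varphi(s):=\wo s\wo$.

Split~$S=S_0\sqcup S_1$ into two sets of pairwise commuting generators. For~$t\in\Z$, set~$S_t:=S_{t\bmod 2}$, and let the \defn{column}~$\col_t$ be a word listing the elements of~$S_t$. Any~$h$ consecutive columns form a reduced expression for~$\wo$, and~$\varphi(S_t)=S_{t+h}$, see~\cite[Chapter~V, \S6, Exercise~2]{Bou}.

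\subsection{Multi-cluster complexes}

Fix~$k\ge1$, set~$p:=h+2k$ and~$m:=kn+N$, and consider the word
$$\Q=q_1\cdots q_m:=\col_1\cdots\col_p.$$
The \defn{multi-cluster complex}~$\SC_k(\Phi)$ consists of the sets of positions in~$\Q$ whose complement contains a reduced expression for~$\wo$. This is the definition of~\cite{CLS} for a bipartite Coxeter element. Other Coxeter elements give isomorphic complexes.

The facets have size~$kn$. By work of A.~Knutson and E.~Miller~\cite{KM}, this complex and all its links are shellable spheres. Thus any position~$i$ of a facet~$I$ can be \defn{flipped} to a unique position~$i'\notin I$ to get another facet, and the facets containing a given face are connected by flips.

We also denote by~$(s,t)$ the position of the letter~$s$ in the column~$\col_t$. We extend this notation to all~$t\in\Z$ by identifying~$(s,t+p)$ with~$(\varphi(s),t)$. Accordingly, we set~$q_{j+m}:=\varphi(q_j)$ for~$j\in\Z$. A word~$s_1\cdots s_N$ represents~$\wo$ if and only if~$s_2\cdots s_N\varphi(s_1)$ does, and if and only if~$s_N\cdots s_1$ does. Therefore, the \defn{rotation}~$(s,t)\mapsto(s,t+2)$ and the \defn{reflection}~$(s,t)\mapsto(s,-t)$ are automorphisms of~$\SC_k(\Phi)$. Any~$2k$ consecutive columns form a facet, so all positions are vertices.

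A \defn{face monomial} is a monomial in variables~$z_1,\dots,z_m$ whose support is a face. We grade monomials by positive integers~$\deg z_j=d_j$. The weight~$d$ is \defn{admissible} if
\begin{equation}
\label{eq:admissible}
d_{s,t-1}+d_{s,t+1}+\sum_{s'\sim s}a_{s's}\,d_{s',t}>0\qquad\text{for all }t\in\Z\text{ and }s\in S_{t+1}.
\end{equation}
For example, if the sum of the positive coroots is~$\sum_s d_s\alpha_s^\vee$, then~$d_{s,t}:=d_s$ is admissible.

\subsection{Cluster algebras}
\label{subsec:clusterAlgebras}

We refer to~\cite{FZ1} for cluster algebras and the Laurent phenomenon. Let~$(a'_{r'r})$ be the Cartan matrix of type~$C_k$, with~$a'_{k-1,k}=-2$ if~$k\ge2$. For~$(s,r)\in S\times[k]$, let~$\eta(s,r)$ be~$1$ if~$s\in S_r$ and~$-1$ otherwise. The \defn{square product}~$\Phi\,\square\,C_k$ is the skew-symmetrizable matrix~$E$ with entries
$$E_{(s',r'),(s,r)}:=\eta(s,r)\,\big(\delta_{s's}\,a'_{r'r}-\delta_{r'r}\,a_{s's}\big).$$
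The algebra~$\cA_k(\Phi)$ is the $\C$-algebra generated by all cluster variables for the exchange matrix~$E$, with no frozen variables.

Mutating all indices of the same sign~$\eta$ turns~$E$ into~$-E$, since the two Cartan matrices act on different factors and thus commute. Alternating the two signs produces cluster variables~$x_{s,r}(t)$ for~$r\in[k]$, $t\in\Z$, and~$s\in S_{t-r+1}$. Those with two consecutive values of~$t$ form a cluster, and
\begin{equation}
\label{eq:Tsystem}
x_{s,r}(t-1)\,x_{s,r}(t+1)=x_{s,r-1}(t)\,x_{s,r+1}(t)+\prod_{s'\sim s}x_{s',r}(t)^{-a_{s's}},
\end{equation}
with the conventions~$x_{s,0}=1$ and~$x_{s,k+1}=x_{s,k-1}$. The substitutions~$t\mapsto t+2$ and~$t\mapsto-t$ send these seeds to one another, up to the sign of~$E$, and hence define automorphisms of~$\cA_k(\Phi)$. The cluster variables of Theorem~\ref{thm:main} are
$$z_{s,t}:=x_{s,1}(t).$$
They only depend on the position~$(s,t)$. This is a form of Zamolodchikov periodicity~\cite{Ke}, which will come out of the proof.

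\begin{example}[Finite type]
For~$k=1$, the algebra~$\cA_1(\Phi)$ is the cluster algebra of type~$\Phi$, and the~$z_{s,t}$ are all its cluster variables.
\end{example}

\begin{example}[Rank one]
\label{exm:rankOne}
The complex~$\SC_2(A_1)$ is the boundary of a triangle, and~$\cA_2(A_1)$ is the cluster algebra of type~$C_2$. It is generated by~$z_1,z_2,z_3$ with the relation~$z_1z_2z_3=z_1+z_2+z_3$. Its three other cluster variables are the~$z_iz_j-1$, so no two of the generators lie in a common cluster.
\end{example}

\begin{example}[Heptagon]
The complex~$\SC_2(A_2)$ is that of $2$-triangulations of the heptagon. Its minimal non-faces are the triples~$\{t-2,t,t+2\}$ modulo~$7$. The corresponding relations in~$\cA_2(A_2)$ are
$$z_{t-2}\,z_t\,z_{t+2}=z_{t-2}\,z_{t+1}+z_{t-1}\,z_{t+2}+z_t-1.$$
They are the $6\times6$ Pfaffians of a skew-symmetric $7\times7$ matrix with entries~$0$, $1$, and~$z_t$ on the edges of length~$1$, $2$, and~$3$ of the heptagon. Compare with~\cite{JW}.
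\end{example}

\subsection{Lie groups}

Let~$G$ be the simply connected split group with root system~$\Phi$. Unless a ring is specified, we consider its complex points. Let~$H$ be its maximal torus, $U$ and~$U^-$ its opposite maximal unipotent subgroups, $B:=HU$, and~$B^-:=HU^-$. Using the standard homomorphisms~$\iota_s:\mathrm{SL}_2\to G$, we set
$$u_s(z):=\iota_s\mat1z01,\qquad l_s(z):=\iota_s\mat10z1,\qquad \dot s:=\iota_s\mat0{-1}10,\qquad b_s(z):=u_s(z)\dot s=\iota_s\mat z{-1}10.$$
The~$b_s(z)$ are the braid matrices of~\cite{CGG}. We lift~$w\in W$ to~$\dot w\in G$ along any reduced expression. The \defn{transposition}~$g\mapsto g^\top$ is the anti-automorphism which fixes~$H$ pointwise and exchanges~$u_s(z)$ with~$l_s(z)$.

Let~$v_s$ be a highest weight vector in the representation of highest weight~$\omega_s$. This representation has a symmetric bilinear form with~$(gv,v')=(v,g^\top v')$ and~$(v_s,v_s)=1$. This form is positive definite over~$\R$, and distinct weight spaces are orthogonal. We set~$\Delta_s(g):=(v_s,gv_s)$, and we denote by~$[g]_s$ the $2\times2$ matrix of the coefficients~$(v,gv')$ for~$v,v'\in\{v_s,\dot sv_s\}$. We will use the following standard facts, see~\cite[Chapters~8 and~9]{Sp} and~\cite{FZB}.

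\begin{enumerate}[(G1)]
\item If~$w(\alpha_s)=\alpha_{s'}$, then~$\dot w\,\iota_s(M)\,\dot w^{-1}=\iota_{s'}(M)$. It follows that the automorphism~$\varphi(g):=\dwo^{-1}(g^\top)^{-1}\dwo$ sends~$\iota_s(M)$ to~$\iota_{\varphi(s)}(M)$.
\item If~$s_1\cdots s_N$ is a reduced expression for~$\wo$, then~$z\mapsto b_{s_1}(z_1)\cdots b_{s_N}(z_N)\dwo^{-1}$ is an isomorphism from affine $N$-space to~$U$. It sends~$0$ to~$1$, and the image of~$z$ has $\alpha_{s_1}$-coordinate~$z_1$.
\item We have~$[\iota_s(M)\,g\,\iota_s(M')]_s=M[g]_sM'$. The image of~$\iota_{s'}$ fixes~$v_s$ for~$s'\ne s$. An element of~$U$ with $\alpha_s$-coordinate~$z$ acts on~$v_s$ and~$\dot sv_s$ as~$u_s(z)$.
\item We have~$\det[g]_s=\prod_{s'\sim s}\Delta_{s'}(g)^{-a_{s's}}$, by~\cite[Theorem~1.17]{FZB}.
\item The cells~$B^-\dot wB$ partition~$G$, and their codimension is the length of~$w$. On such a cell, $\Delta_s$ vanishes identically if~$s$ occurs in~$w$, and nowhere otherwise.
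\end{enumerate}

We call~$\gamma\,g\,\varphi(\gamma)^{-1}$ a \defn{twisted conjugate} of~$g$. By definition of~$\varphi$,
\begin{equation}
\label{eq:twisted}
\big(\gamma\,g\,\varphi(\gamma)^{-1}\big)\,\dwo^{-1}=\gamma\,\big(g\,\dwo^{-1}\big)\,\gamma^\top.
\end{equation}
Twisted conjugation thus preserves the symmetry of~$g\dwo^{-1}$. Note that~$g'\varphi(g)$ is a twisted conjugate of~$gg'$. This lifts the rotation of words to~$G$.

\section{The proof}

In view of Section~\ref{subsec:clusterAlgebras}, Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}
\label{thm:revised}
The cluster variable~$z_{s,t}$ only depends on the position~$(s,t)$, and the face monomials in these variables form a basis of~$\cA_k(\Phi)$. For any admissible weight, every other monomial is a linear combination of face monomials of smaller degree.
\end{theorem}

We proceed in three steps:
\begin{enumerate}[(i)]
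\item We define an algebra~$A$ by requiring a product of braid matrices along~$\Q$ to be symmetric.
\item We expand the elements of~$A$ in Laurent series at each facet, and compare these expansions along flips. This shows that the face monomials form a basis of~$A$.
\item We identify~$A$ with~$\cA_k(\Phi)$.
\end{enumerate}

\subsection{Symmetric products}

The symmetric elements of~$G$ are the fixed points of an involution, so they form a smooth closed subvariety. The group~$G$ acts on it by~$\sigma\mapsto\gamma\sigma\gamma^\top$. All orbits are open, since a symmetric tangent vector~$\xi\sigma$ is the image of~$\xi/2$ under the derivative of the action. In particular,
$$\cP:=\{\gamma\gamma^\top\mid\gamma\in G\}$$
is smooth, irreducible, and closed in~$G$. It contains~$H$, as every element of~$H$ is a square.

In this subsection and the next two, $z_1,\dots,z_m$ are indeterminates. We set
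$$\Sigma(z):=b_{q_1}(z_1)\cdots b_{q_m}(z_m)\,\dwo^{-1}\qquad\text{and}\qquad\beta(z):=b_{q_1}(z_1)\cdots b_{q_{kn}}(z_{kn}).$$
Let~$X\subset\C^m\times H$ be the scheme defined by the condition~$\Sigma(z)\,y\in\cP$. Its coordinate ring~$R$ is an algebra over~$K:=\C[H]$. We denote by~$A$ its specialization at~$y=1$. The role of the parameter~$y$ is to make~$X$ smooth.

\begin{lemma}
\label{lem:transversal}
For any word~$s_1\cdots s_\ell$, the map from~$B^-\times\C^\ell$ to~$G/B$ which sends~$(\gamma,z)$ to~$\gamma\,b_{s_1}(z_1)\cdots b_{s_\ell}(z_\ell)B$ is smooth.
\end{lemma}

\begin{proof}
For~$\ell=0$, this is the orbit map of the open cell. For~$\ell>0$, project~$G/B$ to the partial flag variety of the minimal parabolic subgroup of~$s_\ell$. The composite does not depend on~$z_\ell$ and is a submersion by induction. The derivative along~$z_\ell$ spans the tangent line to the fiber of the projection.
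\end{proof}

\begin{proposition}
\label{prop:smooth}
The scheme~$X$ is smooth and irreducible of dimension~$kn+n$. Its projection to~$\C^{kn}\times H$ is an isomorphism over the open set where no~$\Delta_s(\beta)$ vanishes. No two of the functions~$\Delta_s(\beta)$ vanish on a common divisor of~$X$.
\end{proposition}

\begin{proof}
By~(G2), we have~$\Sigma(z)y=\beta uy$, where~$u\in U$ is freely parametrized by the last~$N$ variables. Thus
\begin{equation}
\label{eq:pairs}
X=\{(z,\sigma)\in\C^{kn}\times\cP\mid\sigma B=\beta(z)B\}.
\end{equation}
Where no~$\Delta_s(\beta)$ vanishes, write~$\beta\in l\theta U$ with~$l\in U^-$ and~$\theta\in H$. By uniqueness of this Gauss decomposition, the only symmetric element of~$\beta Uy$ is~$l\,\theta y\,l^\top$, and it belongs to~$\cP$. This proves the second statement.

The map~$B^-\times X\to\cP$ which sends~$(\gamma,z,\sigma)$ to~$\gamma\sigma\gamma^\top$ is the base change along~$\cP\to G/B$ of the map of Lemma~\ref{lem:transversal}. It is therefore smooth, and so is~$X$. It pulls~$\Delta_s$ back to~$\Delta_s(\beta)$, up to a unit. Since~$\Delta_s$ is nonzero on~$\cP$, the open set considered above is dense in~$X$. This proves the first statement.

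It remains to see that~$\Delta_s$ and~$\Delta_{s'}$ vanish on no common divisor of~$\cP$ for~$s\ne s'$. Otherwise, the functions~$\Delta_s(\gamma\gamma^\top)$ and~$\Delta_{s'}(\gamma\gamma^\top)$ vanish on a common prime divisor of~$G$. Their zero sets are stable under left multiplication by the maximal parabolic subgroups containing~$B^-$ that omit~$s$ and~$s'$ respectively. These two groups are connected, so both stabilize the divisor. As they generate~$G$, this is impossible.
\end{proof}

\subsection{Three operations}

Let~$\Lambda$ be an $\R$-algebra which is complete for the $\eps$-adic topology, where~$\eps$ is not a zero divisor. We work in~$G(\Lambda[\eps^{-1}])$. An element~$\tau\in H(\Lambda[\eps^{-1}])$ is \defn{large} if~$\alpha_s(\tau)^{-1}\in\eps\Lambda$ for all~$s\in S$. A \defn{chain} on a word~$s_1\cdots s_\ell$ is a product
$$g=b_{s_1}(\zeta_1)\,\tau_1\cdots b_{s_\ell}(\zeta_\ell)\,\tau_\ell,$$
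whose \defn{entries}~$\zeta_j$ belong to~$\Lambda$ and whose \defn{torus factors}~$\tau_j$ are large. The next three lemmas turn our product into a chain, remove letters from a chain, and decide when a short chain gives a symmetric element.

\begin{lemma}[Rescale]
\label{lem:rescale}
Let~$d$ be admissible. After multiplying~$d$ by a positive integer, there are cocharacters~$\nu_1,\dots,\nu_m$, with~$\langle\alpha_s,\nu_j\rangle>0$ for all~$s$ and~$j$, such that
$$\prod_{j\in[m]}b_{q_j}(\eps^{-d_j}\zeta_j)\qquad\text{and}\qquad\prod_{j\in[m]}b_{q_j}(\zeta_j)\,\nu_j(\eps^{-1})$$
are twisted conjugate by an element of the torus.
\end{lemma}

\begin{proof}
Let~$i<i'$ be consecutive occurrences of~$s$ in the sequence~$(q_j)_{j\in\Z}$. By~\eqref{eq:admissible}, the number
$$\delta:=d_i+d_{i'}+\sum_{i<j<i'}a_{q_js}\,d_j$$
is positive. Set~$\langle\alpha_s,\nu_j\rangle:=\delta/(i'-i)$ for~$i\le j<i'$. Doing so for all such pairs defines rational cocharacters~$\nu_j$. By the choice of~$\delta$, there are unique rational cocharacters~$\mu_j$ with
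$$\langle\alpha_{q_j},\mu_j\rangle=d_j\qquad\text{and}\qquad\mu_{j+1}=\mu_j-d_j\alpha_{q_j}^\vee+\nu_j=q_j(\mu_j)+\nu_j.$$
They satisfy~$\mu_{j+m}=\varphi(\mu_j)$, and they become integral after scaling~$d$. For~$\theta_j:=\mu_j(\eps^{-1})$, we have~$b_{q_j}(\eps^{-d_j}\zeta_j)=\theta_j\,b_{q_j}(\zeta_j)\,q_j(\theta_j)^{-1}$ and~$q_j(\theta_j)^{-1}\theta_{j+1}=\nu_j(\eps^{-1})$. The two products are thus twisted conjugate by~$\theta_1$.
\end{proof}

\begin{lemma}[Absorb]
\label{lem:absorb}
Let~$g$ be a chain, and let~$J$ be a proper subset of its positions whose entries are invertible in~$\Lambda$. Then~$g$ is twisted conjugate to a chain on the subword outside~$J$, with entries~$\zeta'_j\equiv\zeta_j$ modulo~$\eps$. Its torus factors are products of elements~$\tau_j$, elements~$\alpha_{s_j}^\vee(\zeta_j)$ with~$j\in J$, their images under~$\varphi$, and elements of~$H(\Lambda)$ congruent to~$1$ modulo~$\eps$.
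\end{lemma}

\begin{proof}
We can remove the letters one at a time. Rotating the chain before and after, we can assume that~$J=\{\ell\}$. Set
$$F(\zeta):=b_{s_1}(\zeta_1)\,\tau_1\cdots\tau_{\ell-2}\,b_{s_{\ell-1}}(\zeta_{\ell-1}).$$
Let~$U_e$, $U_e^-$, and~$H_e$ be the subgroups of~$U(\Lambda)$, $U^-(\Lambda)$, and~$H(\Lambda)$ of elements congruent to~$1$ modulo~$\eps^e$. For a large~$\tau$, we have~$\tau^{-1}U_e\tau\subset U_{e+1}$ and~$\tau U_e^-\tau^{-1}\subset U_{e+1}^-$. For~$e\ge1$, the Gauss decomposition gives~$U_eU_e^-\subset U_e^-H_eU_e$.

The elements of~$U$ with vanishing $\alpha_s$-coordinate form a subgroup normalized by the image of~$\iota_s$, and similarly in~$U^-$. Moreover~$u_s(a)b_s(z)=b_s(z+a)$ and~$b_s(z)l_s(a)=b_s(z-a)$. Moving one factor at a time, we obtain for~$u\in U_e$ and~$l\in U_e^-$ that
\begin{equation}
\label{eq:push}
u\,F(\zeta)\in F(\zeta')\,U_e\qquad\text{and}\qquad F(\zeta)\,l\in U_e^-\,F(\zeta''),
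\end{equation}
for some~$\zeta'$ and~$\zeta''$ congruent to~$\zeta$ modulo~$\eps^e$.

The identity~$b_s(z)=l_s(z^{-1})\,\alpha_s^\vee(z)\,u_s(-z^{-1})$ shows that~$g$ has the form
\begin{equation}
\label{eq:form}
F(\zeta)\,l\,\tau\,u,\qquad\text{with }l\in U_e^-,\ \tau\text{ large, and }u\in U_e,
\end{equation}
for~$e=1$ and~$\tau=\tau_{\ell-1}\alpha_{s_\ell}^\vee(\zeta_\ell)\tau_\ell$. We now increase~$e$ by two twisted conjugations.

First, \eqref{eq:form} is twisted conjugate to~$\varphi(u)F(\zeta)\,l\,\tau$. Push~$\varphi(u)$ to the right by~\eqref{eq:push}, then through~$l$ by the Gauss decomposition, and finally through~$\tau$. We obtain~$F(\zeta')\,l_1\,\tau'\,u_1$ with~$l_1\in U_e^-$, $\tau'\in H_e\tau$, and~$u_1\in U_{e+1}$.

Second, push~$l_1$ to the left by~\eqref{eq:push}, and rotate it to the right end. We obtain~$F(\zeta'')\,\tau'\,u_1l_2$ with~$l_2\in U_e^-$. Here~$u_1l_2\in U_e^-H_{e+1}U_{e+1}$, by uniqueness of the Gauss decomposition modulo~$\eps^{e+1}$. Moving the lower unipotent factor through~$\tau'$ gives the form~\eqref{eq:form} for~$e+1$.

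This step changes~$\zeta$ by multiples of~$\eps^e$ and~$\tau$ by a factor in~$H_e$. The conjugating elements belong to~$G(\Lambda)$ and are congruent to~$1$ modulo~$\eps^e$. All these data thus converge. In a faithful representation, the powers of~$\eps$ in the denominators stay bounded, so we can pass to the limit, where~$l=u=1$.
\end{proof}

\begin{lemma}[Flip]
\label{lem:flip}
Let~$g$ be a chain on~$s_1\cdots s_\ell$.
\begin{enumerate}[(i)]
\item Assume that this word is a reduced expression for~$\wo$. Then~$g\dwo^{-1}$ is symmetric if and only if all entries vanish. It is then a product of $W$-conjugates of the torus factors.
\item Assume that deleting either of two positions~$i<i'$ leaves a reduced expression for~$\wo$. Then there are~$\kappa_1,\kappa_2\in\eps\Lambda$, which are products of values of roots on the torus factors, such that~$g\dwo^{-1}$ is symmetric as soon as~$\zeta_i\zeta_{i'}=\kappa_1+\kappa_2$ and all other entries vanish.
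\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), move all torus factors to the right. This multiplies the entries by units of~$\Lambda[\eps^{-1}]$. By~(G2), we get~$g\dwo^{-1}=u\theta$ with~$u\in U$ and~$\theta\in H$, where~$u=1$ exactly when all entries vanish. Such a product is symmetric only for~$u=1$.

For~(ii), we rotate to assume that~$i=1$, and we set~$s:=s_1$ and~$s':=s_{i'}$. The element~$w:=s_2\cdots s_{i'-1}$ satisfies~$sw=ws'$, and~$ws'$ is longer than~$w$. Hence~$w(\alpha_{s'})=\alpha_s$. Consider the roots~$\rho_j:=s_j\cdots s_2(\alpha_s)$ for~$j\in[\ell]$, with~$\rho_1=\alpha_s$. We have
$$\rho_j=\begin{cases}s_{j+1}\cdots s_{i'-1}(\alpha_{s'})&\text{if }j<i',\\-s_j\cdots s_{i'+1}(\alpha_{s'})&\text{if }j\ge i'.\end{cases}$$
As~$s_2\cdots s_\ell$ is reduced, $\rho_j$ is positive in the first case and negative in the second. Therefore
$$\kappa_1:=\prod_{j<i'}\rho_j(\tau_j)^{-1}\qquad\text{and}\qquad\kappa_2:=\prod_{j\ge i'}\rho_j(\tau_j)$$
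belong to~$\eps\Lambda$. If all entries but~$\zeta_1$ and~$\zeta_{i'}$ vanish, we can move~$u_{s'}(\zeta_{i'})$ to the left by~(G1). This yields
$$g\dwo^{-1}=b_s(\zeta_1)\,u_s(\zeta_{i'}/\kappa_1)\,\theta=\iota_s\begin{pmatrix}\zeta_1&\zeta_1\zeta_{i'}/\kappa_1-1\\1&\zeta_{i'}/\kappa_1\end{pmatrix}\theta,$$
where~$\theta:=\prod_j s_2\cdots s_j(\tau_j)$ satisfies~$\alpha_s(\theta)=\kappa_2/\kappa_1$. The statement follows, since~$\iota_s(M)\theta$ is symmetric when~$M_{12}=\alpha_s(\theta)M_{21}$.
\end{proof}

\subsection{The basis of face monomials}

Fix an admissible weight~$d$, scaled as in Lemma~\ref{lem:rescale}, and substitute~$z_j=\eps^{-d_j}\zeta_j$. We give~$\zeta_j$ the degree~$d_j$. For a face~$J$ and a facet~$I$, we set
$$\Lambda^J:=K[\zeta_1,\dots,\zeta_m][\zeta_j^{-1}\mid j\in J][[\eps]]\qquad\text{and}\qquad K_I:=K[\zeta_i^{\pm1}\mid i\in I].$$
By Lemma~\ref{lem:rescale}, the element~$\Sigma(z)\,y\,\dwo$ is twisted conjugate to a chain on~$\Q$, in which~$y$ only modifies the last torus factor. Over~$\Lambda^J$, Lemma~\ref{lem:absorb} turns it into a chain on the complement of~$J$, with entries~$\zeta'_j\equiv\zeta_j$ modulo~$\eps$. We call it the \defn{chain of~$J$}.

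\begin{proposition}
\label{prop:expansion}
For each facet~$I$, there are unique values~$\zeta_j\in K_I[[\eps]]$, for~$j\notin I$, which make~$\Sigma(z)y$ symmetric. They are divisible by~$\eps$, and they define an injective homomorphism
$$\mathrm{ex}_I:R\to K_I(\!(\eps)\!).$$
For any~$f\in R$, the coefficient of~$\eps^{-e}$ in~$\mathrm{ex}_I(f)$ is homogeneous of degree~$e$.
\end{proposition}

\begin{proof}
A choice of values is a continuous homomorphism~$\Lambda^I\to K_I[[\eps]]$ over~$K_I[[\eps]]$. By~\eqref{eq:twisted} and Lemma~\ref{lem:flip}\,(i), it makes~$\Sigma(z)y$ symmetric exactly when it kills the entries~$\zeta'_j$ of the chain of~$I$. The substitution~$\zeta_j\mapsto\zeta'_j$ is the identity modulo~$\eps$, and is thus an automorphism of~$\Lambda^I$. So there is a unique solution, and it vanishes modulo~$\eps$. For this solution,
\begin{equation}
\label{eq:diagonal}
\Sigma(z)\,y=\gamma\,\theta\,\gamma^\top
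\end{equation}
with~$\theta$ in the torus. This is a point of~$\cP$, so we obtain~$\mathrm{ex}_I$. Its image contains~$K[z_i\mid i\in I]$, which has transcendence degree~$kn+n$. As~$R$ is a domain of this dimension, $\mathrm{ex}_I$ is injective.

For~$\lambda\in\C^\times$, the automorphism~$\eps\mapsto\lambda\eps$, $\zeta_i\mapsto\lambda^{d_i}\zeta_i$ fixes~$z_i$ for~$i\in I$. By uniqueness, it fixes the expansions of all~$z_j$. This proves the last statement.
\end{proof}

The \defn{order} of a nonzero~$f\in R$ is the largest~$e$ such that~$\eps^{-e}$ appears in some~$\mathrm{ex}_I(f)$. For a polynomial~$P\in K[\zeta_1,\dots,\zeta_m]$, let~$P|_I$ be obtained by setting the variables outside~$I$ to zero. If~$P$ is homogeneous of degree~$e$, then
\begin{equation}
\label{eq:leading}
\mathrm{ex}_I\big(P(z)\big)\in\eps^{-e}\big(P|_I+\eps K_I[[\eps]]\big).
\end{equation}

\begin{proposition}
\label{prop:glue}
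Let~$f\in R$ have order~$e$, and let~$P_I$ be the coefficient of~$\eps^{-e}$ in~$\mathrm{ex}_I(f)$. Then there is a $K$-linear combination~$P$ of face monomials of degree~$e$ such that~$P|_I=P_I$ for all facets~$I$. In particular, $e\ge0$.
\end{proposition}

\begin{proof}
Consider two adjacent facets~$I=J\cup\{i\}$ and~$I'=J\cup\{i'\}$. Lemma~\ref{lem:flip}\,(ii) applies to the chain of~$J$. Let~$O$ be the quotient of~$\Lambda^J$ by the equations~$\zeta'_i\zeta'_{i'}=\kappa_1+\kappa_2$ and~$\zeta'_j=0$ for~$j\notin I\cup I'$. Then
$$O/\eps O=K[\zeta_j^{\pm1}\mid j\in J][\zeta_i,\zeta_{i'}]/(\zeta_i\zeta_{i'}).$$
Regard these as equations over~$K_I[[\eps]]$ in the unknowns~$\zeta_j$ for~$j\notin I$. Modulo~$\eps$, they have the solution zero, with the invertible Jacobian determinant~$\pm\zeta_i$. By Hensel's lemma, this solution lifts to~$K_I[[\eps]]$. The lift makes~$\Sigma(z)y$ symmetric, so it is the solution of Proposition~\ref{prop:expansion}. The same holds for~$I'$.

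We thus have homomorphisms from~$O$ to~$K_I[[\eps]]$ and to~$K_{I'}[[\eps]]$ which compute the two expansions of any polynomial in~$z$. Modulo~$\eps$, they set~$\zeta_{i'}$ and~$\zeta_i$ to zero respectively. These two restrictions are jointly injective on~$O/\eps O$.

Lift~$f$ to a polynomial in~$z$, and write its image in~$O[\eps^{-1}]$ as~$\eps^{-e'}o$, with~$o\in O$ and~$e'\ge e$ minimal. If~$e'>e$, then both restrictions of~$o$ vanish, so that~$o\in\eps O$, which contradicts the minimality. Hence~$P_I$ and~$P_{I'}$ are the two restrictions of an element of~$O/\eps O$. In other words, $P_I$ contains no negative power of~$\zeta_i$, and~$P_I$ and~$P_{I'}$ have the same terms supported on~$J$.

Since every position of~$I$ can be flipped, $P_I$ is a polynomial. Since the facets containing a given face are connected by flips, a face monomial has the same coefficient in all~$P_I$ for which~$I$ contains its support. These coefficients define~$P$, which is homogeneous of degree~$e$ by Proposition~\ref{prop:expansion}.
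\end{proof}

\begin{proposition}
\label{prop:basis}
The face monomials form a basis of~$R$ over~$K$, and of~$A$ over~$\C$. In both algebras, every other monomial is a linear combination of face monomials of smaller degree.
\end{proposition}

\begin{proof}
The top degree part of a nontrivial combination of face monomials has a nonzero restriction to some facet. By~\eqref{eq:leading}, the face monomials are thus linearly independent in~$R$.

With the notation of Proposition~\ref{prop:glue}, the difference~$f-P(z)$ is zero or has order less than~$e$. Since orders are non-negative, induction shows that~$f$ is a combination of face monomials of degree at most~$e$. A monomial which is not a face monomial restricts to zero on each facet, so its order is less than its degree. The statements for~$A$ follow by specializing the free $K$-module~$R$.
\end{proof}

\begin{corollary}
\label{coro:domain}
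The algebra~$A$ is a domain, and its field of fractions is the field of rational functions in~$z_1,\dots,z_{kn}$.
\end{corollary}

\begin{proof}
Specializing~$y=1$ gives homomorphisms from~$A$ to the domains~$\C[\zeta_i^{\pm1}\mid i\in I](\!(\eps)\!)$. They are jointly injective by Proposition~\ref{prop:basis} and~\eqref{eq:leading}. We show that none of them kills~$\Delta_s(\beta)$.

For~$y=1$, the construction of Proposition~\ref{prop:expansion} works over~$\R$. Order the field~$\R(\zeta_i\mid i\in I)$ so that all~$\zeta_i$ are positive, and order Laurent series in~$\eps$ by their lowest coefficient. By Lemmas~\ref{lem:rescale}, \ref{lem:absorb}, and~\ref{lem:flip}\,(i), all characters are positive on the element~$\theta$ in~\eqref{eq:diagonal}. Hence
$$\Delta_s(\beta)=\Delta_s(\Sigma(z))=(\gamma^\top v_s,\theta\gamma^\top v_s)>0.$$
So the~$\Delta_s(\beta)$ are not zero divisors in~$A$, and~$A$ embeds in its localization at these elements. By Proposition~\ref{prop:smooth}, the latter is a localization of~$\C[z_1,\dots,z_{kn}]$.
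\end{proof}

\subsection{The cluster structure}

Principal minors serve as cluster variables in the work of S.-W.~Yang and A.~Zelevinsky~\cite{YZ} and of L.~Shen and D.~Weng~\cite{ShW}, and we use them in the same way. Given variables~$z_{s,t}$ for all~$t\in\Z$ and~$s\in S_t$, we set~$\Pi_t:=\prod_{s\in S_t}b_s(z_{s,t})$ and
$$T_{s,r}(t):=\Delta_s(\Pi_{t-r+1}\cdots\Pi_{t+r-1})\qquad\text{for }r\ge1\text{ and }s\in S_{t-r+1}.$$
We also set~$T_{s,0}:=1$. Note that~$T_{s,1}(t)=z_{s,t}$. By~(G3), letters different from~$s$ at either end of a product do not affect~$\Delta_s$.

\begin{lemma}
\label{lem:minors}
As polynomials in independent variables~$z_{s,t}$, the~$T_{s,r}(t)$ with~$r\ge1$ are irreducible and pairwise non-proportional. They satisfy the recurrence~\eqref{eq:Tsystem} for all~$r\ge1$.
\end{lemma}

\begin{proof}
Write~$T_{s,r}(t)=\Delta_s(g\,b_s(z))=zM_{11}+M_{12}$, where~$z=z_{s,t+r-1}$ and~$M=[g]_s$. By Lemma~\ref{lem:transversal}, the polynomial~$M_{11}=\Delta_s(g)$ is nonzero. By~(G4) and~(G5), the entries~$M_{11}$ and~$M_{12}$ can only vanish together when~$g$ lies in a cell of codimension at least~$2$. By Lemma~\ref{lem:transversal} again, they are coprime, so~$T_{s,r}(t)$ is irreducible. It involves~$z_{s,t+r-1}$ but no other variable of this or a later column. The analogous statement holds for its first column. Its variables thus determine~$s$, $r$, and~$t$.

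Write now~$\Pi_{t-r}\cdots\Pi_{t+r}=b\,g\,b'$ with~$b:=b_s(z_{s,t-r})$ and~$b':=b_s(z_{s,t+r})$. A calculation with $2\times2$ matrices gives
$$\Delta_s(bg)\,\Delta_s(gb')=\Delta_s(g)\,\Delta_s(bgb')+\det[g]_s.$$
By~(G4), this is~\eqref{eq:Tsystem}.
\end{proof}

We now evaluate these polynomials in~$A$, where~$z_{s,t}$ is the generator at position~$(s,t)$.

\begin{lemma}
\label{lem:fold}
In~$A$, we have~$T_{s,k+1}(t)=T_{s,k-1}(t)$.
\end{lemma}

\begin{proof}
We have~$\Pi_{t+p}=\varphi(\Pi_t)$ in~$A$. By~\eqref{eq:twisted}, the product of any~$p$ consecutive columns with~$\dwo^{-1}$ is therefore symmetric. Start this product at the column~$t-k$. By~(G2), it equals~$gu$, where~$g:=\Pi_{t-k}\cdots\Pi_{t+k-1}$ and where~$u\in U$ has $\alpha_s$-coordinate~$z:=z_{s,t+k}$. So the matrix~$[g]_s\mat1z01$ is symmetric. Its upper right entry is~$\Delta_s(g\,b_s(z))=T_{s,k+1}(t)$. If we write~$g=b_s(z_{s,t-k})\,g'$, its lower left entry is~$\Delta_s(g')=T_{s,k-1}(t)$.
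\end{proof}

For~$(s,r)\in S\times[k]$, let~$x_{s,r}$ be the one of~$T_{s,r}(k)$ and~$T_{s,r}(k+1)$ which is defined. It is a polynomial in the variables~$z_1,\dots,z_{kn}$ of the first~$2k$ columns. In particular, $x_{s,k}=\Delta_s(\beta)$.

\begin{proposition}
\label{prop:firstInclusion}
The field of fractions of~$A$ is isomorphic to that of~$\cA_k(\Phi)$, with~$T_{s,r}(t)$ corresponding to~$x_{s,r}(t)$ for all~$r\in[k]$. Under this isomorphism, $A\subseteq\cA_k(\Phi)$.
\end{proposition}

\begin{proof}
By~\eqref{eq:twisted}, the rotation of the positions is an automorphism of~$A$. A power of it sends any~$T_{s,r}(t)$ with~$r\in[k]$ to a nonzero polynomial in the first~$2k$ columns. By Corollary~\ref{coro:domain}, all these elements are thus nonzero in~$A$. By Lemmas~\ref{lem:minors} and~\ref{lem:fold}, they satisfy~\eqref{eq:Tsystem} with its two conventions. Consequently, all~$z_{s,t}$ are rational functions of the~$kn$ elements~$x_{s,r}$. As the field of fractions of~$A$ has transcendence degree~$kn$, these elements are algebraically independent. We identify them with the cluster of Section~\ref{subsec:clusterAlgebras} for~$t\in\{k,k+1\}$. The recurrence then identifies~$T_{s,r}(t)$ with~$x_{s,r}(t)$ for all~$t$. In particular, the generators of~$A$ are cluster variables.
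\end{proof}

For the reverse inclusion, we return to the smooth variety~$X$ and apply the codimension two argument of~\cite{BFZ,FP}.

\begin{proposition}
\label{prop:secondInclusion}
Every cluster variable of~$\cA_k(\Phi)$ belongs to~$A$.
\end{proposition}

\begin{proof}
We first find an exchange partner~$x'_{s,r}\in R$ for each~$x_{s,r}$. For~$r<k$, it is~$T_{s,r}(k+2)$ or~$T_{s,r}(k-1)$. This polynomial only involves the first~$2k$ columns, and Lemma~\ref{lem:minors} gives its exchange relation.

For~$r=k$, write~$\sigma=\beta uy$ as in~\eqref{eq:pairs}, and set
$$(\sigma_s,\beta_s,y_s):=\begin{cases}(\sigma,\ \beta,\ y)&\text{if }s\in S_1,\\(\beta^\top\sigma^{-1}\beta,\ \beta^\top,\ y^{-1})&\text{if }s\in S_0.\end{cases}$$
In both cases, $\sigma_s\in\beta_sUy_s$, and~$X$ is the variety of pairs~$(z,\sigma_s)\in\C^{kn}\times\cP$ with~$\sigma_sB=\beta_s(z)B$. The letter~$s$ lies in the first column of~$\beta$ if~$s\in S_1$, and in its last column if~$s\in S_0$. Computing the first column of the symmetric matrix~$[\sigma_s]_s$ as in Lemma~\ref{lem:fold}, we find
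$$[\sigma_s]_s=\omega_s(y_s)\begin{pmatrix}x_{s,k}&\pm x_{s,k-1}\\\pm x_{s,k-1}&x'_{s,k}\end{pmatrix},$$
where~$x_{s,0}=1$. This defines~$x'_{s,k}\in R$, and~(G4) gives
$$x_{s,k}\,x'_{s,k}=x_{s,k-1}^2+\alpha_s(y_s)^{-1}\prod_{s'\sim s}x_{s',k}^{-a_{s's}}.$$
We thus have all exchange relations of a seed with cluster~$(x_{s,r})$, exchange matrix~$\pm E$, and~$n$ frozen variables~$\alpha_s(y_s)^{-1}$, which are units of~$R$.

We claim that at most one~$x_{s,r}$ vanishes on any prime divisor~$D$ of~$X$, and that its partner~$x'_{s,r}$ then does not. If no~$x_{s,k}$ vanishes on~$D$, then~$D$ meets the open subset of~$\C^{kn}\times H$ of Proposition~\ref{prop:smooth}, and the claim follows from Lemma~\ref{lem:minors}.

Assume now that~$x_{s,k}$ vanishes on~$D$. By Proposition~\ref{prop:smooth}, the other~$x_{s',k}$ do not, so~$\beta\in B^-\dot sB$ at a general point of~$D$. The variety~$\cP$ has dimension~$N+n$, since it has an open subset isomorphic to~$U^-\times H$. The fibers of~$\cP\to G/B$ over the $(N-1)$-dimensional orbit~$B^-\dot sB/B$ are permuted transitively by~$B^-$, and their union is not dense. They have thus dimension at most~$n$. Hence the projection of~$D$ to~$\C^{kn}$ has dimension at least~$kn-1$, and it is dense in the irreducible hypersurface~$x_{s,k}=0$. By Lemma~\ref{lem:minors}, no other variable of the cluster vanishes on~$D$.

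To treat~$x'_{s,k}$, take a general point~$(z,\sigma_s)$ of~$D$, and write~$\sigma_sB=l\dot sB$ with~$l\in U^-$. For~$a\in\C$, the element~$\gamma_a:=l\,l_s(a)\,l^{-1}$ of~$U^-$ fixes this flag. The curve~$a\mapsto(z,\gamma_a\sigma_s\gamma_a^\top)$ thus lies in~$X$. It is contained in the zero set of~$x_{s,k}$ and passes through a general point of~$D$, so it lies in~$D$. The matrix~$M:=[\sigma_s]_s$ has~$M_{11}=0$, and~$M_{12}\ne0$ by~(G4). Along the curve, its lower right entry becomes~$M_{22}+2aM_{12}$ by~(G3). So~$x'_{s,k}$ does not vanish on~$D$, and the claim is proved.

Let~$f$ be any cluster variable obtained from our seed with frozen variables. By the Laurent phenomenon~\cite{FZ1}, it is a Laurent polynomial over~$K$ in the initial cluster and in each adjacent cluster. By the claim, for any prime divisor~$D$, one of these clusters has no variable vanishing on~$D$. So~$f$ has no pole on the smooth affine variety~$X$, and~$f\in R$. Clear the denominator of its expansion in the initial cluster, and set~$y=1$. As the~$x_{s,r}$ are nonzero in the domain~$A$, the image of~$f$ in~$A$ is the corresponding cluster variable of~$\cA_k(\Phi)$.
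\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:revised}]
Propositions~\ref{prop:firstInclusion} and~\ref{prop:secondInclusion} identify~$A$ with~$\cA_k(\Phi)$, and the generator at position~$(s,t)$ with~$x_{s,1}(t)$. The statement now follows from Proposition~\ref{prop:basis}.
\end{proof}

\subsection{Stanley--Reisner degeneration}

We conclude with the consequences announced in the introduction. They extend properties of finite type cluster algebras~\cite{INT} to all~$k$, and they are analogues in all crystallographic types of properties of Pfaffian ideals~\cite{JW,CS}.

\begin{corollary}
Let~$\mathcal I$ be the ideal of relations among the cluster variables~$z_1,\dots,z_m$.
\begin{enumerate}[(i)]
\item For any admissible weight, the initial ideal of~$\mathcal I$ is the Stanley--Reisner ideal of~$\SC_k(\Phi)$.
\item The ideal~$\mathcal I$ is generated by one relation for each minimal non-face, which expands the product of its variables in face monomials. The rotation and the reflection permute these relations.
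\item The algebra~$\cA_k(\Phi)$ is Gorenstein.
\item The variables of any facet form a transcendence basis of its field of fractions.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:revised}, the initial forms of the relations in~(ii) generate the Stanley--Reisner ideal. These relations reduce any polynomial to a combination of face monomials, without changing its face monomials of top degree. Since the face monomials are linearly independent, this proves~(i) and the first part of~(ii). The second part follows from the uniqueness of the expansions.

The Rees algebra of the degree filtration is positively graded. Its quotient by the homogenizing variable~$\eps$ is the Stanley--Reisner ring of a sphere, which is Gorenstein. So the Rees algebra is Gorenstein, and so are its localization~$\cA_k(\Phi)[\eps^{\pm1}]$ and~$\cA_k(\Phi)$ itself. Finally, all monomials in the~$kn$ variables of a facet belong to the basis, which proves~(iv).
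\end{proof}

\end{document}
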